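\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}
\def\Fb{\overline{\mathbb F}_p}\def\Zb{\overline{\mathbb Z}_p}\def\Qb{\overline{\mathbb Q}}
\def\O{{\cal O}}\def\T{{\sf T}}\def\R{{\cal R}}\def\ord{{\rm ord}}\def\pr{{\rm pr}}
\begin{document}

\begin{center}
{\LARGE\bf Isolated algebraic cycles on hypersurfaces:\\[4pt] finiteness modulo $p$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Baldi, Klingler and Ullmo conjecture that the Hodge locus of hypersurfaces of even dimension $n$ and degree $d$ is not Zariski dense when $(n-2)(d-2)\geq 8$. They have proved this for the components of positive dimension in moduli. We treat the isolated points which carry an algebraic cycle, or more generally a Tate cycle. We prove that there is a dense open subset $U$ of the parameter space such that, for every large prime $p$, these points have only finitely many reductions in $U(\Fb)$. All but finitely many of the points which reduce into $U$ are defined over one extension of $\Q_p$, whose degree does not depend on $p$. No assumption is made on heights, ramification or Newton polygons. The main step is a bound for the ramification of such points over a base of any dimension.
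\end{abstract}

\section{Introduction}

Let $n=2k$ and $d\geq 3$ satisfy
\begin{equation}\label{range}
(n-2)(d-2)\geq 8.
\end{equation}
The first cases are sextic fourfolds, quartic sixfolds and cubic tenfolds. We write $I_N$ for the set of $(i_0,\ldots,i_{n+1})\in\Z^{n+2}$ with entries between $0$ and $d-2$ and with sum $N$. Following \cite{MV}, we consider the deformation
\begin{equation}\label{family}
X_t\subset\P^{n+1}:\quad x_0^d+\cdots+x_{n+1}^d-\sum_{j\in I_d}t_jx^j=0
\end{equation}
of the Fermat variety. It has $m:=\#I_d$ parameters, and a general hypersurface is isomorphic to some $X_t$. Let $\T\subset\mathbb A^m$ be the set where $X_t$ is smooth.

A very general $X_t$ has no nonzero primitive Hodge cycle. According to \cite[Conjecture 3.5]{BKU}, the same should be true on a Zariski open subset of $\T$. By \cite[Theorem 1.5]{BKU}, the components of positive dimension of the Hodge locus, such as those studied in \cite{MV}, lie in a proper closed subset. What remains is a countable set of isolated points, which variational methods do not see. This article is about the isolated points that come from algebraic cycles.

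For a prime $p$ let $\Zb$ be the ring of integers of $\Qb_p$. A {\it primitive Tate cycle} of a smooth hypersurface $X$ over $\Qb_p$ is a nonzero element of $H^n_{\rm prim}(X,\Q_p(k))$ fixed by the Galois group of some finite extension of $\Q_p$. An algebraic cycle of dimension $k$ gives one, unless its class is proportional to that of a linear section.

In \S\ref{secmon} we choose a nonzero polynomial $\Delta\in\Z[t]$, which depends only on $n$ and $d$, such that $U:=\{\Delta\neq0\}$ lies in $\T$. Thus $U(\Zb)$ is the set of $s\in\Zb^m$ for which $\Delta(s)$ is a unit. We put
$$
\Sigma_p:=\{s\in U(\Zb)\mid X_s\hbox{ has a primitive Tate cycle}\}.
$$

\begin{theo}\label{ram}
There are integers $e_0$ and $p_0$, depending only on $n$ and $d$, such that for $p\geq p_0$ and $s\in\Sigma_p$ the extension $\Q_p(s)/\Q_p$ is tamely ramified, with ramification index dividing $e_0$.
\end{theo}

From this we obtain our main result. Let $\Q_{p^f}$ be the unramified extension of $\Q_p$ of degree $f$.

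\begin{theo}\label{main}
There is an integer $f_0$, depending only on $n$ and $d$, such that for $p\geq p_0$ all but finitely many points of $\Sigma_p$ have coordinates in $\Q_{p^{f_0}}(p^{1/e_0})$. In particular, $\Sigma_p$ is finite modulo every power of $p$.
\end{theo}

Here are two consequences. The first one is a Noether--Lefschetz theorem which holds for all the lifts of a hypersurface at once.

\begin{coro}\label{lift}
There is a nonempty Zariski open subset $\cal U$ of the scheme over $\Z$ of smooth hypersurfaces of degree $d$ in $\P^{n+1}$ with the following property. For every prime $p$, only finitely many isomorphism classes in ${\cal U}(\Fb)$ lift to a hypersurface over $\Zb$ with a primitive Tate cycle.
\end{coro}

Hence, if a hypersurface over a number field reduces at one place above $p$ to any other point of ${\cal U}(\Fb)$, then all its algebraic classes are multiples of linear sections, and it satisfies the Tate conjecture with $\Q_p$-coefficients. The second consequence is a finiteness statement over $\Qb$, for points of arbitrary degree and height.

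\begin{coro}\label{slice}
Let $p\geq p_0$ and $j\in I_d$. Let $\alpha$ be an algebraic number such that every place of $\Q(\alpha)$ above $p$ has local degree greater than $e_0f_0$. Consider the points $s\in U(\Qb)$ with $s_j=\alpha$ such that, at some place above $p$, $s$ is integral and $\Delta(s)$ is a unit. Then $X_s$ has a nonzero primitive algebraic class for only finitely many of them.
\end{coro}

A further finiteness theorem is given in \S\ref{secfew}. These results do not prove the conjecture of Baldi, Klingler and Ullmo. They say nothing about Hodge cycles which are not known to be Tate, nor about points whose reduction lies on $\Delta=0$. We also do not exclude that $\Sigma_p$ has infinitely many points over the field in Theorem \ref{main}. The polynomial $\Delta$ and the constants are not made explicit.

Several results on isolated points are known. Over a curve, Cadoret and Tamagawa \cite{CT} prove finiteness for points of bounded degree. Maulik and Poonen \cite{MP} prove that the locus where the Picard number jumps is $p$-adically nowhere dense. Baldi, Binyamini and Urbanik \cite{BBU} prove that Hodge generic algebraic points are dense.

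Our model is the $p$-adic approach to the Manin--Mumford conjecture of Raynaud, Coleman and Buium \cite{Ra,Co,Bu}, in which ramified and unramified points are treated separately. Theorem \ref{ram} plays the role of Coleman's theorem. The closest works known to us extend that approach to the Zilber--Pink problem in a fixed abelian variety. Dogra and Pandit \cite{DP} obtain finiteness modulo $p$ and bounded degree for curves, and Dogra and Saha \cite{DS} treat unramified points of subvarieties. In our problem the base has large dimension, the Newton polygon varies, and there is no group law with which to control ramification.

The proofs use the following tools.
\begin{enumerate}
\item The theorem of \cite{BKU}, for $\T$ and for $\T\times\T$.
\item The Ax--Schanuel theorem \cite{BT,BCFN}. We apply it to $p$-adic periods as Lawrence and Venkatesh do in \cite{LV}. We also spread it out to large primes through a bound for multiplicities, an idea used by Urbanik and Yang in \cite{UY}.
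\item Dwork's Frobenius equation, restricted to a disc through the ramified point as in the theory of Breuil and Kisin.
\end{enumerate}
The new ingredient is in \S\ref{secelem} and \S\ref{secram}. If a point is very ramified, then its ring of integers modulo $p$ has many automorphisms, and these move the point. We show that they move the periods of the cycle along an {\it algebraic curve of degree at most $2n+3$}. The Ax--Schanuel theorem forbids this.

\section{Monodromy of subvarieties}\label{secmon}

Let $H$ be the bundle of primitive de Rham cohomologies $H^n_{\rm dR}(X_t)_{\rm prim}$ on $\T$, with its Gauss--Manin connection and its intersection form. Let $F:=F^kH$, and let $b$ and $c$ be the ranks of $H$ and $H/F$. By Griffiths' description of the Hodge numbers, $c=\sum_{j=1}^k\#I_{jd-n-2}$.

Condition (\ref{range}) says that $(k-1)d\geq n+2$, so the term $j=k-1$ is nonzero. The function $\#I_N$ is nondecreasing for $N\leq(k+1)(d-2)$, and $kd-n-2\geq d$, so the term $j=k$ is at least $m$. Therefore
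\begin{equation}\label{cm}
c\geq m+1.
\end{equation}
The intersection form is not zero on $F$, because $I_{(k+1)(d-2)}$ is not empty.

Put $G={\rm SO}(b)$. We call an irreducible subvariety $Z\subset\T_\C^r$ {\it moving} if none of its $r$ projections is constant. We call it {\it full} if the connected algebraic monodromy group of $\bigoplus\pr_i^*H$ over its smooth locus is $G^r$.

\begin{prop}\label{gamma}
There are a dense open subset $U\subset\T$ and a closed subset $\Gamma\subset U\times U$, both defined over $\Q$, such that:
\begin{enumerate}
\item $\Gamma$ is an equivalence relation whose classes have at most $\gamma$ elements, for some integer $\gamma$;
\item a moving subvariety of $U_\C^r$ is full, unless it lies in $\pr_{ij}^{-1}(\Gamma)$ for some $i<j$.
\end{enumerate}
\end{prop}

\begin{proof}
The variety $\T$ is full by \cite{Be}. By the infinitesimal Torelli theorem we may shrink it so that the period map is an immersion. Under (\ref{range}) the variation of Hodge structures has level at least three \cite[Corollary 1.6]{BKU}, and so does the product variation on $\T^2$. Then \cite[Theorem 1.5]{BKU} says that, for $r=1,2$, the union $B_r$ of the moving strict special subvarieties of $\T^r$ is a finite union of such subvarieties.

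A strict special subvariety is not full. Conversely, let $Z$ be moving and not contained in $B_r$. Then $Z$ is Hodge generic, so its connected monodromy group is normal in $G^r$ by \cite{An}. This group has nontrivial projection to each factor, so $Z$ is full. Thus $B_r$ is the union of the moving subvarieties which are not full. The algebraic monodromy group is the differential Galois group of a regular connection defined over $\Q$. Hence $B_r$ is stable under ${\rm Aut}(\C)$, and is defined over $\Q$.

Take $U=\T\setminus B_1$ and $\Gamma=B_2\cap U^2$. The set $\Gamma$ is symmetric and contains the diagonal. The monodromy Lie algebra of a component of $\Gamma$ is a proper subalgebra of $\mathfrak{so}(b)^2$ which maps onto both factors. It is therefore the graph of an automorphism. A fibre of positive dimension of $\Gamma\to U$ would have monodromy algebra $0\times\mathfrak{so}(b)$, so all fibres are finite.

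After shrinking $U$, both projections $\Gamma\to U$ are \'etale. Each component of $\Gamma\times_U\Gamma$ is then \'etale over $U$. Its image in $U^2$ under the outer projections is moving, and its monodromy algebra is again a graph. This image lies in $\Gamma$, which proves 1. Part 2 follows from Goursat's lemma: a subalgebra of a product of simple Lie algebras which maps onto each pair of factors is the whole product.
\end{proof}

We shrink $U$ further and fix a model $U={\rm Spec}\,\Z[t,1/\Delta]$, with $d$ dividing $\Delta$. We require that $X_t$ is smooth over $U$, that $H$ is free, and that $F$ is spanned by part of a basis, which we fix. We also require that the map from ${\rm GL}_{n+2}\times U$ to the space of forms of degree $d$ is \'etale. This is possible because the corresponding map for $\T$ is \'etale at the Fermat point.

In our basis, parallel transport from $t$ to $t+z$ is given by the Taylor series
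$$
\tau(t,z)=\sum_\alpha A_\alpha(t)\frac{z^\alpha}{\alpha!},\qquad A_0=1,
$$
where the matrices $A_\alpha$ have entries in $\Z[t,1/\Delta]$.

\section{Ax--Schanuel theorem}\label{secax}

We use the following statement, see \cite[Theorem A]{BCFN}. Let $P\to Y$ be a principal bundle under a connected semisimple complex group, with a flat algebraic connection whose Galois group is the whole group. Let $S\subset P$ be an algebraic subvariety whose dimension is at most that of the group. Then an irreducible analytic germ of positive dimension in the intersection of $S$ with a horizontal leaf projects into a subvariety of $Y$ with smaller Galois group.

\begin{lemm}\label{ax}
Let $\Omega$ be a field isomorphic to $\C$. Let $t_1(x),\ldots,t_r(x)\in U(\Omega[[x]])$ be nonconstant formal arcs such that no pair $(t_i(x),t_j(x))$, $i<j$, lies in $\Gamma$. Let $V$ be a quadratic space over $\Omega$, let $g_i(x):V[[x]]\to t_i^*H$ be horizontal isometries, and let $A\subset\P(V)$ be a closed subvariety. Suppose that some point $a$ of $A$ over an extension of $\Omega((x))$ satisfies $g_i(x)a\in\P(F)$ for all $i$. Then $\dim A>r(c-m)$.
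\end{lemm}

\begin{proof}
We identify $\Omega$ with $\C$. Let $P\to U^r$ be the bundle of $r$-tuples of isometries $g_i:V\to H_{t_i}$. Let $S\subset P$ be the closed subset where $A$ meets $\bigcap g_i^{-1}\P(F)$. The orthogonal group has two orbits in $\P(H_t)$, namely a quadric and its complement. The space $\P(F)$ meets each of them in codimension $c$. Hence
$$
\dim S\leq rm+r\dim G+\dim A-rc.
$$
Suppose that $\dim A\leq r(c-m)$, so that $\dim S\leq\dim G^r$. Over the covering of $U^r$ given by the choice of orientations, $P$ is a $G^r$-bundle with Galois group $G^r$. The formal arc $(t_i(x),g_i(x))_i$ lies in $S$ and in a leaf, and so in an analytic branch of positive dimension of their intersection. By the theorem above, $(t_1(x),\ldots,t_r(x))$ lies in a subvariety which is not full. This contradicts Proposition \ref{gamma}.
\end{proof}

Let $\O$ be the ring of integers of $\C_p$, and let $v$ be the valuation with $v(p)=1$. The valuation of a vector is the minimum of those of its entries. A vector is {\it unimodular} if its valuation is $0$. Put $D_\eta=\{z\in\O^m\mid v(z)\geq\eta\}$. For $\eta\geq\frac2{p-1}$ and $z\in D_\eta$ we have
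\begin{equation}\label{dp}
v(z^\alpha/\alpha!)\geq|\alpha|\eta/2,
\end{equation}
and so $\tau(t,z)\in{\rm GL}_b(\O)$ for $t\in U(\O)$. The next proposition is a version of Lemma \ref{ax} which is valid modulo $p$.

\begin{prop}\label{zero}
There is an integer $\nu$ such that the following holds for all large $p$. Let $t\in U(\O)$, let $\frac2{p-1}\leq\eta\leq\frac4{p-1}$, and let $A\subset\P^{b-1}$ be a curve over $\C_p$ of degree at most $2n+3$.
\begin{enumerate}
\item There are at most $\nu^m$ points $z\in D_\eta$ such that $\tau(t,z)A$ meets $\P(F)$.
\item Consider the points $z\in D_\eta$ such that $\tau(t,z)a\in F$ modulo $p$ for some unimodular vector $a$ with $[a]\in A$. They form at most $\nu^m$ classes modulo vectors of valuation greater than $\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Adding lines to $A$, we may assume that it has degree $2n+3$. Its Chow form $R(\ell,\ell')$ is a polynomial in two linear forms, which vanishes exactly when $\{\ell=\ell'=0\}$ meets $A$. Let $\cal C$ be the closure, in the projective space over $\Z$ of such polynomials, of the Chow variety of effective $1$-cycles of degree $2n+3$.

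For $(t,R)\in U\times\cal C$, regard $R(\ell\tau(t,z),\ell'\tau(t,z))$ as a polynomial in two forms $\ell,\ell'$ which vanish on $F$. Its coefficients are power series in $z$. Let $\mathfrak a$ be the ideal which they generate. In characteristic zero, the zeros of $\mathfrak a$ are the $z$ for which $\tau(t,z)A$ meets $\P(F)$. By Lemma \ref{ax} with $r=1$ and by (\ref{cm}), they contain no nonconstant formal arc. So $\mathfrak a$ has finite colength.

The condition that $\mathfrak a+(z)^{\nu+1}$ has colength at most $\nu$ is open on $U\times\cal C$ over $\Z[1/\nu!]$. In characteristic zero it is equivalent, by Nakayama's lemma, to $\mathfrak a$ having colength at most $\nu$. These open sets therefore increase with $\nu$ and cover the fibre over $\Q$. One of them contains this fibre, and hence also the fibres over all large primes. We fix such a $\nu$ and assume in addition that $p>4\nu+2$.

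Scale the Chow form of $A$ so that it defines a point of ${\cal C}(\O)$. The $\O$-module $\O[z]/(\mathfrak a+(z)^{\nu+1})$, where the series are truncated at order $\nu$, is generated by $\nu$ elements. By the Cayley--Hamilton theorem it is killed by $P_i(z_i)$, for a monic polynomial $P_i$ of degree $\nu$ over $\O$. So there are $\O[z]$-linear combinations of the generators of $\mathfrak a$ of the form
$$
h_i=P_i(z_i)+\sum_{|\alpha|>\nu}h_{i,\alpha}\frac{z^\alpha}{\alpha!},\qquad h_{i,\alpha}\in\O,\quad i=1,\ldots,m.
$$
On $D_\eta$ the sum has valuation at least $(\nu+1)\eta$. This is clear for the terms with $|\alpha|<p$, and follows from (\ref{dp}) for the others. We may assume that $\eta$ is rational, since this is the only case that we use. Write $z=\rho Z$ with $v(\rho)=\eta$. The polynomial $P_i(\rho Z_i)$ has a coefficient of valuation $\nu\eta$. After division by a constant of valuation at most $\nu\eta$, the series $h_i$ therefore lies in $\O\langle Z\rangle$, and its reduction is a nonzero polynomial $\bar h_i(Z_i)$ of degree at most $\nu$.

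By successive approximation, $\C_p\langle Z\rangle/(h_1,\ldots,h_m)$ is spanned by the monomials with all exponents less than $\nu$. This proves 1.

Now let $z$ and $a$ be as in 2, and let $\ell,\ell'$ be forms over $\O$ which vanish on $F$. Since $a$ is unimodular, $\ell\tau$ and $\ell'\tau$ are congruent modulo $p$ to forms which vanish on $a$. Hence $R(\ell\tau,\ell'\tau)\in p\O$. The residue field is infinite, so all the generators of $\mathfrak a$ vanish at $z$ modulo $p$. Thus $v(h_i(z))\geq1>\nu\eta$, and the reduction of $Z_i$ is a root of $\bar h_i$. This proves 2.
\end{proof}

Here and below, radii $\eta$ are understood to be rational.

\section{Tate cycles and Frobenius}\label{secfrob}

Let $W=W(\Fb)\subset\O$ and $K_0=W[1/p]$, and let $\sigma$ be the Frobenius automorphism of $K_0$. For a power series, the exponent $\sigma$ means that $\sigma$ is applied to its coefficients and to its center. We recall some standard facts, see \cite{Ka,BO}.

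Write $t^p$ for the point with coordinates $t_j^p$. The crystalline Frobenius is a horizontal map $\Phi(t):H_{t^p}\to H_t$ which multiplies the intersection form by $p^n$. Its matrix has entries in the $p$-adic completion of $\Z_p[t,1/\Delta]$.

Let $K/K_0$ be a finite extension and $s\in U(\O_K)$. Let $s_0\in U(W)$ be the Teichm\"uller point with the same reduction $\bar s$. Then $H_{s_0}\otimes K_0$, with the operator $\varphi=\Phi(s_0)\sigma$, is the primitive crystalline cohomology of $X_{\bar s}$. A vector $\delta_0$ in it extends to the horizontal section $\delta(t)=\tau(s_0,t-s_0)\delta_0$. This series has coefficients in $K_0$ and converges for $v(t-s_0)>0$. The map $\delta_0\mapsto\delta(s)$ is the Berthelot--Ogus comparison with the de Rham cohomology of $X_s$.

By the crystalline comparison theorem \cite{Ts}, a primitive Tate cycle of $X_s$ gives a vector $\delta_0\neq0$ with $\varphi\delta_0=p^k\delta_0$ and $\delta(s)\in F$. Two horizontal sections which agree at $s_0$ are equal, so
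\begin{equation}\label{tate}
\Phi(t)\delta^\sigma(t^p)=p^k\delta(t),\qquad\delta(s)\in F,\qquad\delta\neq0.
\end{equation}
In the proofs of Theorems \ref{ram} and \ref{main} we use only (\ref{tate}).

\section{An elementary problem on power series}\label{secelem}

Let $K/K_0$ have degree $e$. Let $\pi$ be a uniformizer of $K$, with minimal polynomial
$$
E(u)=u^e-p\,\varepsilon(u),\qquad\varepsilon\in W[u],\quad\varepsilon(0)\in W^\times.
$$
Fix an integer $a\geq2$ and consider the disc $D=\pi+\pi^a\O$. The minimum of $v(E)$ on $D$ is $1+\beta/e$ for an integer $\beta$. On $D$, every linear factor of $E$ has valuation at least $1/e$, and $u-\pi$ has valuation at least $2/e$. So $\beta\geq1$.

We introduce a variable $w=E(u)/(pu^\beta)$. More precisely, let $\R$ be the $u$-adic completion of
$$
W[u,w]/(u^e-pQ),\qquad Q:=\varepsilon(u)+u^\beta w.
$$
The element $Q$ is a unit of $\R$, and $u$ is not a zero divisor. We have
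\begin{equation}\label{quot}
\R/(u^e)=\Fb[u,w]/(u^e),\qquad\R/(w)=\O_K.
\end{equation}
Since $\R/(u)=\Fb[w]$ is a domain, the order $\ord$ of divisibility by $u$ is a valuation on $\R[1/u]$, with $\ord(p)=e$. A series in $K_0[[u]]$ which converges on the open unit disc defines an element of $\R[1/u]$.

Elements of $\R[1/u]$ can be evaluated at points of $D$. At $\pi+x\pi^a$, the residue of $w$ is a nonconstant polynomial in the residue of $x$. Indeed, it is nonzero by the choice of $\beta$, and it vanishes at $x=0$. So the residue of $w$ takes every value in $\Fb$, and
\begin{equation}\label{sup}
\min_Dv(h)=\ord(h)/e\qquad\hbox{for all }h\in\R[1/u].
\end{equation}
For $r>0$ we write $v_r(\sum a_iu^i)=\min_i(v(a_i)+ir)$.

\begin{prop}\label{poly}
Let $\delta\in K_0[[u]]^b$ be nonzero and convergent on the open unit disc, and assume that
\begin{equation}\label{growth}
v_{1/2e}(\delta)\geq v_{1/e}(\delta)-k.
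\end{equation}
Put $N=\ord(\delta)$. Then there are an integer $L$ and a vector $\Psi\in W[u,w]^b$ of degree at most $4k+3$ in $w$ such that
$$
u^{-N}\delta\equiv Q^{-L}\Psi(u,w)\pmod{u^e}.
$$
\end{prop}

The point is that the degree does not depend on $K$ or on $D$.

\begin{proof}
Truncating $\delta$ at a high order changes neither the hypothesis nor the conclusion, so we assume that it is a polynomial. Write $\delta=\sum_jC_j(u)E(u)^j$ with $\deg C_j<e$. For $r\leq1/e$ we have $v_r(E)=v_r(u^e)$. Euclidean division then gives
$$
v_r(\delta)=\min_j\big(v_r(C_j)+jer\big).
$$
Put $\psi=v_{1/e}(\delta)$. Taking $r=1/2e$ and using (\ref{growth}), we get
\begin{equation}\label{tail}
v_{1/e}(C_j)+j\geq v_{1/2e}(C_j)+j\geq\psi-k+j/2.
\end{equation}
In particular, the minimum $\psi$ of the left hand side is attained at some $j\leq2k$.

Substitute $E=pu^\beta w$, and expand the coefficients in powers of $p$ with Teichm\"uller digits. Then $\delta$ becomes a sum of terms
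\begin{equation}\label{terms}
\xi\,p^lu^{i+j\beta}w^j=\xi\,u^{le+i+j\beta}Q^{-l}w^j,\qquad l\in\Z,\quad0\leq i<e,
\end{equation}
with $\xi\in W^b$ unimodular. For a fixed $j$ the orders $le+i+j\beta$ are distinct, and their minimum is $e(v_{1/e}(C_j)+j)+j\beta$. Terms of the same order with different $j$ do not cancel, because $Q$ is constant modulo $u$. Hence $N$ is the smallest order of a term, and $N\leq e\psi+2k\beta$.

By (\ref{tail}), a term with $j\geq2k+2$ has order at least $e\psi+e+j\beta\geq N+e$. So only the terms with $j\leq2k+1$ and $N\leq le+i+j\beta<N+e$ contribute to $u^{-N}\delta$ modulo $u^e$.

If $\beta\geq e$, then $Q\equiv\varepsilon(u)$ does not involve $w$, and we take $L=0$. If $\beta<e$, the exponents $l$ of the contributing terms differ by at most $2k+2$. We take $L$ to be the largest of them, and the degree in $w$ is at most $(2k+2)+(2k+1)$.
\end{proof}

\section{Proof of Theorem \ref{ram}}\label{secram}

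Let $p$ be large, let $s\in\Sigma_p$ and $K=K_0(s)$, and let $s_0$ and $\delta$ be as in \S\ref{secfrob}. We will prove that
\begin{equation}\label{near}
v(s-s_0)\geq\frac2{p-1}.
\end{equation}
This implies the theorem. Indeed, $\delta(t)$ has coefficients in $K_0$, so every conjugate $s'$ of $s$ over $K_0$ satisfies $\delta(s')\in F$ and (\ref{near}). Apply part 1 of Proposition \ref{zero} at $t=s_0$, with $A$ a line through $[\delta_0]$. We get $[K:K_0]\leq\nu^m$. So we can take $e_0=(\nu^m)!$, and we choose $p_0>2e_0+1$.

From now on we assume that (\ref{near}) is false, and we keep the notation $e,\pi,E$ of \S\ref{secelem}.

\medskip\noindent{\bf A disc through $s$.}
Choose $s(u)\in W[u]^m$ with $s(0)=s_0$ and $s(\pi)=s$. We write $\delta(u)$ for $\delta(s(u))$. Since $s(u)^p\equiv s^\sigma(u^p)$ modulo $p$, equation (\ref{tate}) gives
$$
p^k\delta(u)=\Phi(s(u))\;\tau\big(s^\sigma(u^p),\,s(u)^p-s^\sigma(u^p)\big)\;\delta^\sigma(u^p).
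$$
Both matrices have entries in $W[[u]]$. Hence $v_r(\delta)\geq v_{pr}(\delta)-k$ for all $r>0$. As $v_r$ is nondecreasing in $r$, condition (\ref{growth}) holds.

Write $s(\pi+h)=s+\sum_{i\geq1}s^{(i)}h^i$ and put
$$
\eta(a)=\min_{i\geq1}\big(v(s^{(i)})+ia/e\big).
$$
This tends to infinity with $a$, and $\eta(a+1)\leq2\eta(a)$ for $a\geq1$. Taking $h=-\pi$, we see that $\eta(1)\leq v(s-s_0)<\frac2{p-1}$. So there is an integer $a\geq2$ such that $\eta:=\eta(a)$ satisfies $\frac2{p-1}\leq\eta\leq\frac4{p-1}$. We use this $a$ to define $D$ and $\R$.

The image of $D$ under $s(u)$ lies in $s+D_\eta$. On this polydisc parallel transport belongs to ${\rm GL}_b(\O)$, so $v(\delta)$ is constant on $D$. By (\ref{sup}), the vector $\delta^\circ:=u^{-N}\delta\in\R^b$ is unimodular at every point of $D$. Its reduction in $\Fb[w]^b$ therefore has no zero.

Let $\Psi$ be given by Proposition \ref{poly}. It follows that $\Psi(\pi,\lambda)$ is unimodular for every $\lambda\in\O$. All the points $[\Psi(\pi,\lambda)]$ lie on one curve $A\subset\P^{b-1}$ of degree at most $4k+3=2n+3$.

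\medskip\noindent{\bf Moving $s$ modulo $p$.}
Let $y\in W$. The map $u\mapsto u_y:=u+yu^a$ sends $D$ to itself, and $u_y/u$ is a unit of $\R$. By (\ref{sup}), the element $w_y:=E(u_y)/(pu_y^\beta)$ lies in $\R$. We obtain a continuous endomorphism $\theta_y$ of $\R$, with $\theta_y(u)=u_y$ and $\theta_y(w)=w_y$.

Since $\delta$ is horizontal,
\begin{equation}\label{move}
\theta_y(\delta^\circ)=(u/u_y)^N\,\tau_y\,\delta^\circ,\qquad\tau_y:=\tau\big(s(u),s(u_y)-s(u)\big).
\end{equation}
Here $\ord(s(u_y)-s(u))\geq e\eta$, so $\tau_y$ converges in $\R$ by (\ref{dp}). The identity holds at each point of $D$, and hence in $\R^b$ by (\ref{sup}). The terms of $\tau_y$ with $|\alpha|\geq p$ have order at least $ep\eta/2>e$. The other terms have entries in $W[[u]]$. Thus $\tau_y$ does not involve $w$ modulo $u^e$.

By (\ref{quot}), for {\it every} $\lambda\in\O$ there is a ring homomorphism
$$
\chi_\lambda:\R\to\O/p,\qquad u\mapsto\pi,\quad w\mapsto\lambda.
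$$
By what we have just seen,
$$
\chi_\lambda(\tau_y)\equiv\tau(s,z_y)\pmod p,\qquad z_y:=s(\pi+y\pi^a)-s.
$$
In the coordinate $x=(u-\pi)/\pi^a$, the map $u\mapsto u_y$ reduces to $x\mapsto x+y$. So the residue of $w_y$ is not constant on $D$, and $w_y$ modulo $u$ is a nonconstant polynomial in $w$. A polynomial over $\O$ with nonconstant reduction has a root in $\O$. We can therefore choose $\lambda=\lambda_y$ such that $\chi_\lambda(w_y)=0$.

By (\ref{quot}), the condition $\delta(s)\in F$ says that the coordinates of $\delta^\circ$ in $H/F$ are divisible by $w$. Those of $\theta_y(\delta^\circ)$ are then divisible by $w_y$. Applying $\chi_{\lambda_y}$ to (\ref{move}), we obtain
$$
\tau(s,z_y)\,\Psi(\pi,\lambda_y)\in F\pmod p\qquad\hbox{for all }y\in W.
$$
Now $z_y$ is a polynomial in $y$ without constant term, and the smallest valuation of its coefficients is $\eta$. So the points $z_y\in D_\eta$ form infinitely many classes modulo vectors of valuation greater than $\eta$. This contradicts part 2 of Proposition \ref{zero}, applied at $t=s$ to the curve $A$. Hence (\ref{near}) holds. \qed

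\section{Galois conjugates and the proof of Theorem \ref{main}}

Let $p\geq p_0$ and $\varpi^{e_0}=p$. By Theorem \ref{ram}, the points of $\Sigma_p$ have coordinates in $K_0(\varpi)$. We extend $\sigma$ to this field by $\sigma\varpi=\varpi$. Then $\sigma s\equiv s^p$ modulo $\varpi$ for $s\in\Sigma_p$. Consider the affinoid
$$
{\cal T}=\{(t_1,\ldots,t_b)\in U(\O)^b\mid t_{i+1}\equiv t_i^p\hbox{ modulo }\varpi\hbox{ for }i<b\}.
$$
Since $v(\varpi)\geq\frac2{p-1}$, the matrices
$$
M_i=p^{-k}\,\Phi(t_i)\,\tau(t_{i+1},t_i^p-t_{i+1})
$$
are analytic on $\cal T$. They are horizontal isometries $H_{t_{i+1}}\to H_{t_i}$. Put $g_1=1$ and $g_{i+1}=M_i^{-1}g_i$. Let ${\cal Y}\subset\cal T$ be the closed analytic subset where $\bigcap_ig_i^{-1}(F)\neq0$.

For $s\in\Sigma_p$, the point $\tilde s=(s,\sigma s,\ldots,\sigma^{b-1}s)$ lies in $\cal Y$. To see this, note that $\delta^\sigma(\sigma s)=\sigma(\delta(s))$. So (\ref{tate}) says that $M_1\sigma(\delta(s))=\delta(s)$ at $\tilde s$. The matrices $\Phi$ and $\tau$ commute with $\sigma$. Hence $g_i\delta(s)=\sigma^{i-1}(\delta(s))\in F$ for all $i$.

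The affinoid $\cal Y$ has finitely many irreducible components. A component on which some $t_i$ is constant contains at most one point $\tilde s$. We claim that every other component lies in $\pr_{ij}^{-1}(\Gamma)$ for some $i<j$.

Suppose that this fails for some component. Take a general smooth point of it, and a formal arc in it through this point with general tangent direction. The projections $t_i(x)$ are nonconstant, and no pair of them lies in $\Gamma$. Trivialize $t_1^*H$ by its space $V$ of horizontal sections. Lemma \ref{ax}, with $\Omega=\C_p$ and $A=\P(V)$, gives $b-1>b(c-m)$. This contradicts (\ref{cm}), and the claim follows.

Therefore, for all but finitely many $s\in\Sigma_p$, there are $0\leq i<j<b$ such that $(\sigma^is,\sigma^js)\in\Gamma$. Since $\Gamma$ is an equivalence relation defined over $\Q$, the whole orbit of $s$ under $\sigma^{j-i}$ lies in one class. So this orbit has at most $\gamma$ elements, and $s$ is fixed by $\sigma^{f_0}$ with $f_0=(b\gamma)!$. The fixed field of $\sigma^{f_0}$ is $\Q_{p^{f_0}}(\varpi)$. Its ring of integers is finite modulo every power of $p$, which gives the last assertion. \qed

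\begin{proof}[Proof of Corollary \ref{lift}]
Remove from $U$ the fibres over the primes less than $p_0$. Let $\cal U$ be the image of the \'etale map from ${\rm GL}_{n+2}\times U$ to the space of forms. By Hensel's lemma, a hypersurface over $\Zb$ whose reduction lies in $\cal U$ is isomorphic to $X_s$ for some $s\in U(\Zb)$. If it has a primitive Tate cycle, then $s\in\Sigma_p$. By Theorem \ref{main} there are finitely many possibilities for $\bar s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slice}]
Fix an embedding $\Qb\subset\Qb_p$. A point in question with a nonzero primitive algebraic class has a Galois conjugate in $\Sigma_p$. The $j$-th coordinate of this conjugate has degree greater than $e_0f_0$ over $\Q_p$. So the conjugate belongs to the finite exceptional set of Theorem \ref{main}.
\end{proof}

\section{Fibres with few Tate cycles}\label{secfew}

For $\bar s\in U(\mathbb F_q)$, consider the eigenvalues of Frobenius on the primitive cohomology of $X_{\bar s}$. Let $\rho(\bar s)$ be the number of those, counted with multiplicity, which are $q^k$ times a root of unity.

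\begin{theo}\label{few}
For $p\geq p_0$ there are only finitely many $s\in\Sigma_p$ with $\rho(\bar s)\leq c-m+1$.
\end{theo}

\begin{proof}
By Theorem \ref{main} we may fix $\bar s$. The vector $\delta_0$ attached to a Tate cycle comes from the crystalline cohomology over a finite extension of $\mathbb F_q$. It therefore lies in the sum of the generalized eigenspaces counted by $\rho(\bar s)$. Let $A$ be the projective space of this sum, so that $\dim A\leq c-m$.

By (\ref{near}), the point $s-s_0$ lies in the closed analytic subset of $D_{2/(p-1)}$ where $\tau(s_0,z)A$ meets $\P(F)$. By Lemma \ref{ax} with $r=1$, this subset contains no nonconstant formal arc. It is an affinoid of dimension zero, and so it is finite.
\end{proof}

For fixed $n$ and growing $d$, both $c-m$ and $b$ have order $d^{n+1}$. Thus $\Sigma_p$ can be infinite only if it accumulates above one of finitely many hypersurfaces over $\mathbb F_{p^{f_0}}$ for which a positive proportion of the Frobenius eigenvalues are of Tate type. We do not know how to exclude this last possibility.

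\end{document}
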